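\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Cov}{Cov}

\title[Annihilating random walks with a relative drift]{Density decay of two-type annihilating random walks with a relative drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that two-type annihilating random walks on $\ZZ^d$, in which the two types have different mean velocities, have density of order $t^{-(d+1)/4}$ for $d\le3$ and of order $1/t$ for $d\ge3$. The particles start from independent Poisson configurations of equal density. This establishes the law for biased diffusion predicted by Kang and Redner in 1984. For $d\ge4$ we also identify the limit of $t$ times the density. It is the expected time that two free walks, one of each type and started together, spend at a common site. The two types may have any finite-range jump rates whose supports each generate $\ZZ^d$.
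\end{abstract}
\maketitle

\section{Introduction}

Consider particles of two types, $A$ and $B$, on $\ZZ^d$. Initially, each site receives independent Poisson numbers of particles of each type, with mean $\theta$. Every particle jumps to each neighboring site at rate one. In addition, $A$-particles jump by $e_1$ at rate $\varepsilon$, and $B$-particles jump by $-e_1$ at rate $\varepsilon$. Whenever both types occupy a site, they are removed in pairs until at most one type is left. Write $a_t(x)$ and $b_t(x)$ for the numbers of particles of the two types at $x$ at time $t$, and put
\[
 \rho_t=\EE a_t(0)=\EE b_t(0).
\]

\begin{theorem}\label{thm:biased}
For every $\varepsilon,\theta>0$, uniformly in $t\ge1$,
\begin{equation}\label{eq:orders}
 \rho_t\asymp
 \begin{cases}
 t^{-1/2},&d=1,\\
 t^{-3/4},&d=2,\\
 t^{-1},&d\ge3.
 \end{cases}
\end{equation}
If $d\ge4$, then $t\rho_t$ converges to a limit that does not depend on $\theta$.
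\end{theorem}

The exponents come from a count of initial fluctuations. By time $t$, a particle can be influenced by a tube of length about $t$ and width about $\sqrt t$. This tube has volume $t^{(d+1)/2}$, so one type outnumbers the other in it by about $t^{(d+1)/4}$. The surplus gives a density $t^{-(d+1)/4}$, which competes with the mean-field density $1/t$. The difficulty is to show that little more than the surplus survives. Since the two types move differently, the mean of $a_t-b_t$ given the initial configuration does not solve a closed linear equation.

Without drift, the slow decay $t^{-d/4}$ was predicted by Ovchinnikov and Zeldovich \cite{OZ} and by Toussaint and Wilczek \cite{TW}. Bramson and Lebowitz \cite{BL91} proved that $\rho_t\asymp t^{-\min\{d/4,1\}}$ when both types perform the same simple random walk, and they later described the spatial structure in low dimensions \cite{BL01}. For symmetric walks with different jump rates, Cabezas, Rolla and Sidoravicius \cite{CRS18} proved the lower bound $c/t$. Johnson, Junge, Lyu and Sivakoff \cite{JJLS} proved the lower bound $c(t\log t)^{-d/4}$ for $d\le3$.

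The exponent $(d+1)/4$ for a relative drift was predicted by Kang and Redner \cite{KR84,KR85}; see also the discussion in Janowsky \cite{Jan}. The closest rigorous results freeze part of the motion. On the line, Elskens and Frisch \cite{EF} obtained the decay $t^{-1/2}$ for particles with two deterministic velocities. Cabezas, Rolla and Sidoravicius \cite{CRS14} found the scaling limit of the flow through the origin of $\ZZ$ when one type drifts and the other is immobile. A system with one immobile type is also called a parking process, and Bou-Rabee and Panagiotis \cite{BP} recently determined its critical scaling. To our knowledge, when both types move and there is a relative drift, the upper bound in \eqref{eq:orders} was not known in any dimension $d\ge2$.

\subsection{General jump rates}

No relation between the motions of the two types is needed. Let $r_A,r_B:\ZZ^d\setminus\{0\}\to[0,\infty)$ be finitely supported, and let a particle of type $i$ jump by $z$ at rate $r_i(z)$. The initial law and the annihilation rule are unchanged. Put
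\[
 v_i=\sum_z z\,r_i(z),\qquad v=v_B-v_A.
\]
Let $W$ be the position of a free $B$-particle minus that of an independent free $A$-particle, with $W_0=0$, and define
\[
 G=\int_0^\infty\PP(W_s=0)\,ds.
\]
If $v\ne0$, then $W$ is transient and $G<\infty$.

\begin{theorem}\label{thm:main}
Suppose that $v\ne0$ and that the support of each of $r_A,r_B$ generates the group $\ZZ^d$. There are $c,C>0$, depending only on $d,r_A,r_B$, such that for every $\theta>0$ and all sufficiently large $t$,
\begin{equation}\label{eq:main}
 c\left(\frac{\sqrt\theta}{t^{(d+1)/4}}+\frac1t\right)
 \le\rho_t\le
 C\left(\frac{\sqrt\theta}{t^{(d+1)/4}}+\frac1t\right).
\end{equation}
If $d\ge4$, then for every $\theta>0$,
\begin{equation}\label{eq:constant}
 t\rho_t=G+O(t^{-1/20}).
\end{equation}
\end{theorem}

Theorem \ref{thm:biased} is a special case, because $\rho_t$ is positive and nonincreasing. Oriented walks are also covered.

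\begin{remark}
For $d=3$, the product $t\rho_t$ eventually lies between two constant multiples of $1+\sqrt\theta$. There is thus no logarithmic correction, but \eqref{eq:constant} fails for large $\theta$. In this sense the critical dimension is exactly three. We do not prove that $t^{(d+1)/4}\rho_t$ converges when $d\le3$.
\end{remark}

The upper bound rests on the following properties of the pair correlations, which require no assumption on the drift or the supports. Define
\begin{gather*}
 \alpha_t(x)=\Cov(a_t(0),a_t(x))-\rho_t\one_{\{x=0\}},\qquad
 \beta_t(x)=\Cov(b_t(0),b_t(x))-\rho_t\one_{\{x=0\}},\\
 \gamma_t(x)=\rho_t^2-\EE[a_t(0)b_t(x)].
\end{gather*}

\begin{proposition}\label{prop:pairs}
For all finitely supported rates and all $t\ge0$, the functions $\alpha_t$ and $\beta_t$ are even, nonnegative and positive definite, and $0\le\gamma_t\le\rho_t^2$. Moreover,
\begin{equation}\label{eq:mass}
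 \sum_x\bigl(\alpha_t(x)+\beta_t(x)+2\gamma_t(x)\bigr)\le2\theta.
\end{equation}
\end{proposition}

\subsection{Proof strategy}

We adapt an idea of Qin \cite{Qin}, who studied a balanced excited random walk through the potential of the mass that the walk itself deposits. In that work, the error caused by using two step laws collapses to a symmetric quadratic form, which is estimated in Fourier space. A packing inequality then relates the potential to the total mass.

Here the potential is generated by the surviving particles. Its kernel is the Green function of the relative motion,
\begin{equation}\label{eq:green}
 g_\lambda(x)=\int_0^\infty e^{-\lambda s}\,\PP(x+W_s=0)\,ds,\qquad\lambda>0.
\end{equation}
Because of the drift, $g=g_\lambda$ is far from even. The usual energy of the signed configuration $a-b$ sees only the even part of $g$, so we use a different one. For $A$-particles at $(x_k)$ and $B$-particles at $(y_l)$, consider
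\begin{equation}\label{eq:energy}
 \sum_{k\ne k'}g(x_k-x_{k'})+\sum_{l\ne l'}g(y_l-y_{l'})
 -\sum_{k,l}g(y_l-x_k)+g(0)\,\#\{\text{$A$-particles}\}.
\end{equation}
Like pairs are counted in both orders. Unlike pairs are counted in one order only, so they carry substantial weight only when they approach each other, as in Glimm's interaction potential \cite{Glimm}. Removing a pair at $z$ changes \eqref{eq:energy} by
\[
 -\sum_kg(x_k-z)-\sum_lg(z-y_l)\le0,
\]
where the sums run over the remaining particles. We can therefore discard all three-particle terms.

Let $\Phi_\lambda(t)$ be the expectation of \eqref{eq:energy} per site. In its time derivative, the like pairs contribute symmetric quadratic forms. The velocities cancel from these forms, and their Fourier multipliers have a sign. The unlike pairs contribute $-\rho_t^2$, up to an error controlled by packing. We obtain
\[
 \rho_t^2\le\lambda\Phi_\lambda(t),\qquad
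 \Phi_\lambda'\le-c\lambda\Phi_\lambda+C\bigl(\theta\lambda^{(d+1)/2}+\lambda^2\bigr),
\]
and taking $\lambda$ of order $1/t$ gives the upper bound.

Section \ref{sec:green} contains the Fourier and packing estimates. Section \ref{sec:pairs} proves Proposition \ref{prop:pairs}, and Section \ref{sec:order} proves \eqref{eq:main}. In Section \ref{sec:constant}, the same potential shows that the rate equation $G\rho'=-\rho^2$ is asymptotically valid for $d\ge4$. For coalescing walks, a rate equation of this kind was justified by van den Berg and Kesten \cite{BK} by other means. Section \ref{sec:extensions} treats an immobile type and slightly unequal densities.

We write $\ip fh=\sum_xf(x)h(x)$, $\check f(x)=f(-x)$ and $\widehat f(\xi)=\sum_xf(x)e^{-i\xi\cdot x}$. Integrals in $\xi$ are over $[-\pi,\pi]^d$ with normalized Lebesgue measure. Constants $c,C>0$ depend only on $d,r_A,r_B$ unless stated otherwise, and their values may vary between occurrences.

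\section{Green function estimates}\label{sec:green}

Assume the hypotheses of Theorem \ref{thm:main}. The walk $W$ has jump rates $r(z)=r_B(z)+r_A(-z)$ and mean $\EE W_s=sv$. The displacements of an unlike pair and of a pair of type $i\in\{A,B\}$ have generators
\begin{align*}
 Lf(x)&=\sum_zr(z)\bigl(f(x+z)-f(x)\bigr),\\
 L_if(x)&=\sum_z\bigl(r_i(z)+r_i(-z)\bigr)\bigl(f(x+z)-f(x)\bigr).
\end{align*}
For summable $f$, each of $Lf$ and $L_if$ has sum zero. The backward equation and the strong Markov property give
\begin{equation}\label{eq:resolvent}
 Lg_\lambda=\lambda g_\lambda-\one_{\{0\}},\qquad
 \sum_xg_\lambda(x)=\frac1\lambda,\qquad 0\le g_\lambda\le G.
\end{equation}
The operator $L_i$ has Fourier multiplier $-2\psi_i$, where
\[
 \psi_i(\xi)=\sum_zr_i(z)\bigl(1-\cos(\xi\cdot z)\bigr).
\]
Since the support of $r_i$ generates $\ZZ^d$,
\begin{equation}\label{eq:elliptic}
 c|\xi|^2\le\psi_i(\xi)\le C|\xi|^2,\qquad\xi\in[-\pi,\pi]^d.
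\end{equation}

The first lemma concerns the quadratic forms of like pairs. Its last assertion uses the frequency splitting of Nash \cite{Nash}.

\begin{lemma}\label{lem:form}
Let $f$ be summable, even and positive definite. For $0<\lambda\le1$ and $i\in\{A,B\}$,
\begin{equation}\label{eq:sign}
 \ip{g_{\lambda/2}}f\le2\ip{g_\lambda}f,\qquad
 \ip{L_ig_\lambda}f\le0.
\end{equation}
Moreover,
\begin{equation}\label{eq:nash}
 \ip{g_\lambda}f\le-\frac C\lambda\ip{L_ig_\lambda}f
 +C\lambda^{(d-1)/2}\sum_x|f(x)|.
\end{equation}
\end{lemma}

\begin{proof}
Put $u=\lambda+\psi_A(\xi)+\psi_B(\xi)$ and $y=\sum_zr(z)\sin(\xi\cdot z)$. By \eqref{eq:green},
\[
 m_\lambda(\xi):=\operatorname{Re}\widehat g_\lambda(\xi)
 =\frac u{u^2+y^2}=\frac1{u+y^2/u}>0.
\]
As $\widehat f$ is real and nonnegative, Parseval's identity gives
\begin{equation}\label{eq:parseval}
 \ip{g_\lambda}f=\int m_\lambda\widehat f,\qquad
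 \ip{L_ig_\lambda}f=-2\int\psi_im_\lambda\widehat f\le0.
\end{equation}
Halving $\lambda$ replaces $u$ by a number in $[u/2,u]$ and leaves $y$ unchanged. Thus $m_{\lambda/2}\le2m_\lambda$, and \eqref{eq:sign} follows.

Choose orthonormal coordinates $\xi=(\xi_1,\xi')$ with first axis along $v$, and put $w=\lambda+|\xi'|^2$. By \eqref{eq:elliptic}, $u$ is comparable to $w+\xi_1^2$. Since $y=v\cdot\xi+O(|\xi|^2)$, we have $|\xi_1|\le C(|y|+u)$. Hence
\[
 m_\lambda(\xi)\le C\,\frac{w+\xi_1^2}{w^2+\xi_1^2}
 \le C\left(1+\frac w{w^2+\xi_1^2}\right).
\]
The integral of the right-hand side over $|\xi_1|\le1$ is bounded uniformly in $w$. Integrating next in $\xi'$ yields
\[
 \int_{|\xi|^2\le\lambda}m_\lambda\le C\lambda^{(d-1)/2}.
\]
Split the first integral in \eqref{eq:parseval} at $|\xi|^2=\lambda$. On the inner region use this estimate and $\widehat f\le\sum|f|$. On the outer region use $1\le C\psi_i/\lambda$. This proves \eqref{eq:nash}.
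\end{proof}

The second lemma is the packing estimate. It limits the potential of a measure whose density and total mass are both bounded.

\begin{lemma}\label{lem:packing}
If $0\le\mu(x)\le h$ for all $x$, then for all $\lambda,T>0$,
\begin{equation}\label{eq:packing}
 \ip{g_\lambda}\mu\le hT+CT^{-(d-1)/2}\sum_x\mu(x).
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{eq:green}, the times $s\le T$ contribute at most $hT$ to $\ip{g_\lambda}\mu$. It remains to show that
\begin{equation}\label{eq:tail}
 \sup_x\int_T^\infty\PP(W_s=x)\,ds\le CT^{-(d-1)/2}.
\end{equation}
For $d=1$, the left-hand side is at most $G$. In any dimension, Fourier inversion and \eqref{eq:elliptic} give $\PP(W_s=x)\le Cs^{-d/2}$. If $W_s=x$, then one of the increments over $[0,s/2]$ and $[s/2,s]$ is at distance at least $|x-sv|/2$ from its mean. Apply Chebyshev's inequality to that increment and the preceding bound to the other one. The two increments are independent, so
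\begin{equation}\label{eq:heat}
 \PP(W_s=x)\le Cs^{-d/2}\min\left\{1,\frac s{|x-sv|^2}\right\}.
\end{equation}
We have $|x-sv|\ge|v|\,|s-s_x|$, where $s_x=x\cdot v/|v|^2$. The integral of \eqref{eq:heat} over $s\in[S,2S]$ is therefore at most $CS^{-(d-1)/2}$. For $d\ge2$, summing over $S=T,2T,4T,\ldots$ proves \eqref{eq:tail}.
\end{proof}

\section{Pair correlation estimates}\label{sec:pairs}

In this section, $r_A$ and $r_B$ are arbitrary finitely supported rates. We first describe the effect of one additional particle. This gives the signs in Proposition \ref{prop:pairs}. The evolution equations for pairs then give \eqref{eq:mass}.

\subsection{One additional particle}

We use the labelled construction of \cite{CRS18}. A particle consists of a type, a label in $[0,1]$ and a path, which it follows until it is removed. Let $\omega$ be a finite set of particles with distinct labels. At time zero and after every jump, apply the following rule at each site. If $k$ living $A$-particles and $l$ living $B$-particles are present, keep the $(k-l)_+$ $A$-particles and the $(l-k)_+$ $B$-particles with the highest labels. Write $\eta_t=a_t-b_t$.

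The next lemma is the tracer property of \cite{BL91,CRS18}. We include the proof because our two types have different step laws.

\begin{lemma}\label{lem:tracer}
Let $p\notin\omega$ be an $A$-particle. At every time, the set of living particles of $\omega\cup\{p\}$ is obtained from that of $\omega$ either by adding one $A$-particle or by deleting one $B$-particle. The same holds with the types exchanged.
\end{lemma}

\begin{proof}
The claim holds before the rule is first applied, and motion preserves it. Consider an application of the rule at the site of the exceptional particle, and let $k,l$ be the counts there in the system $\omega$. In the other system, the difference of the counts is $k-l+1$.

If $k\ge l$, the first system keeps its top $k-l$ $A$-particles. The second keeps the top $k-l+1$ members of the same set, enlarged by at most one element. These include the former ones.

If $k<l$, the first system keeps its top $l-k$ $B$-particles. The second keeps the top $l-k-1$ members of the same set, reduced by at most one element. These are among the former ones.

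At all other sites the two systems agree. Induction over the jumps completes the proof.
\end{proof}

Call the position $Z_s$ of the exceptional particle the \emph{tracer}. Adding $p$ increases $\eta_s$ by $\one_{\{Z_s\}}$. The exceptional particle is determined by the past, and it can be replaced only by a particle at the same site. Suppose that the paths are independent random walks, given the types, labels and starting points. Then $Z$ jumps at each moment with rates $r_A$ or $r_B$, according to the current type of the exceptional particle.

Now take the particles to form a Poisson process, with $\theta$ particles of each type per site on average, uniform labels, and random walk paths. Let $\omega_n$ consist of those starting in $[-n,n]^d$. Pass from $\omega_n$ to $\omega_{n+1}$ by adding particles in the order of their labels. Each tracer has bounded jumps and bounded jump rate. For a fixed finite set and a fixed time interval, the probability that the two systems differ there is thus $O(e^{-n})$. By Borel--Cantelli, the configurations stabilize locally, and their limit is the infinite system. The same estimate shows that shifting the boxes does not change the limit, so its law is translation invariant. Finally, $a_t(x)$ and $b_t(x)$ are dominated by Poisson variables of mean $\theta$. Hence all their joint moments converge as $n\to\infty$.

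\begin{proof}[Proof of the signs in Proposition \ref{prop:pairs}]
Fix $t$ and work with $\omega=\omega_n$. Let $\chi(p,\omega)$ indicate that $p$ is alive at time $t$ in the system $\omega\cup\{p\}$. Let $\chi(p,q,\omega)$ indicate that both $p$ and $q$ are alive at time $t$ in $\omega\cup\{p,q\}$.

An added particle that is alive at time $t$ must be the exceptional particle of Lemma \ref{lem:tracer}. Deleting it then changes the status of no other particle. Therefore
\begin{equation}\label{eq:factor}
 \chi(p,q,\omega)\le\chi(p,\omega)\chi(q,\omega).
\end{equation}
If $p$ and $q$ have the same type, equality holds. Indeed, by the same lemma, adding a particle never shortens the life of a particle of its own type.

Let $\pi_i$ be the intensity measure of the particles of type $i$ in $\omega_n$. Write $p(t)$ for the position of the path of $p$ at time $t$, and define
\[
 \Lambda_i(x)=\int\chi(p,\omega)\one_{\{p(t)=x\}}\,\pi_i(dp)\in[0,\theta].
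\]
We use the Mecke equation \cite[Theorem 4.4]{LP}. It states that the expected sum of a nonnegative functional over distinct points $p_1,\ldots,p_k$ of a Poisson process $\omega$ equals the integral, against the $k$-fold intensity, of its expectation in $\omega\cup\{p_1,\ldots,p_k\}$. With \eqref{eq:factor}, it gives
\begin{align*}
 \EE a_t(x)&=\EE\Lambda_A(x),\\
 \EE[a_t(x)a_t(y)]-\one_{\{x=y\}}\EE a_t(x)&=\EE[\Lambda_A(x)\Lambda_A(y)],\\
 \EE[a_t(x)b_t(y)]&\le\EE[\Lambda_A(x)\Lambda_B(y)].
\end{align*}
The first two identities also hold for type $B$.

By Lemma \ref{lem:tracer}, both $\Lambda_A(x)$ and $-\Lambda_B(y)$ increase when an $A$-particle is added to $\omega$, and decrease when a $B$-particle is added. The Harris--FKG inequality \cite[Theorem 20.4]{LP} states that two bounded functionals with this property have nonnegative covariance. Consequently,
\[
 \Cov(a_t(x),a_t(y))-\one_{\{x=y\}}\EE a_t(x)=\Cov(\Lambda_A(x),\Lambda_A(y))
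\]
is a positive semidefinite matrix with nonnegative entries. The same is true for type $B$, and $\Cov(a_t(x),b_t(y))\le0$. These properties pass to the limit $n\to\infty$. The bound $\gamma_t\le\rho_t^2$ is immediate from the definition.
\end{proof}

\subsection{Evolution of pairs}

The densities of ordered pairs of distinct particles with displacement $x$ are
\[
 F^A_t(x)=\rho_t^2+\alpha_t(x),\qquad
 F^B_t(x)=\rho_t^2+\beta_t(x),\qquad
 F_t(x)=\rho_t^2-\gamma_t(x),
\]
for the types $AA$, $BB$ and $AB$, respectively. Since a site never holds both types,
\begin{equation}\label{eq:exclusion}
 F_t(0)=0.
\end{equation}
View each transition as a jump, followed by the removal of one pair if the target site holds the opposite type. Let $\nu_t$ be the expected rate of removals at the origin. Let $k^i_t(x)\ge0$ be this rate weighted by the number of particles of type $i$ left at $x$ after the removal. By Poisson domination, all these quantities are bounded uniformly in $x$ and $t$.

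Apply Dynkin's formula to $a(0)$ and to the products of two occupation numbers, and use translation invariance. This gives $\rho_t'=-\nu_t$ and, for summable $f$,
\begin{align}
 \frac d{dt}\ip f{F^i_t}&=\ip{L_if}{F^i_t}-\ip{f+\check f}{k^i_t},\qquad i\in\{A,B\},\label{eq:like}\\
 \frac d{dt}\ip f{F_t}&=\ip{Lf}{F_t}-\ip f{k^B_t}-\ip{\check f}{k^A_t}-f(0)\nu_t.\label{eq:unlike}
\end{align}
In each line, the first term accounts for the jumps and the other terms count the pairs lost in a removal. In \eqref{eq:like}, the removed particle can be either member of the ordered pair. In \eqref{eq:unlike}, the lost pairs are the removed $A$ with a remaining $B$, a remaining $A$ with the removed $B$, and the removed pair itself. All functions of time here are locally absolutely continuous, and derivatives are understood almost everywhere.

\begin{proof}[Proof of the mass bound in Proposition \ref{prop:pairs}]
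For $0<\delta\le1$, put $f(x)=e^{-\delta|x|}$ and
\begin{align*}
 U(t)&=2\rho_t+\ip f{F_t^A+F_t^B-2F_t}\\
 &=2\rho_t+\ip f{\alpha_t+\beta_t+2\gamma_t}
 =\sum_xf(x)\Cov(\eta_t(0),\eta_t(x)).
\end{align*}
In particular, $U(0)=2\theta$. Since $f$ is even and $f(0)=1$, all removal terms cancel in the derivative, and
\[
 U'(t)=\ip{L_Af}{\alpha_t}+\ip{L_Bf}{\beta_t}+2\ip{Lf}{\gamma_t}.
\]
Each of $|L_Af|$, $|L_Bf|$ and $|Lf|$ is at most $C\delta f$. The signs already proved give $U'\le C\delta U$, so $U(t)\le2\theta e^{C\delta t}$. Letting $\delta\downarrow0$ proves \eqref{eq:mass} by monotone convergence.
\end{proof}

\section{The order of the density}\label{sec:order}

We return to the hypotheses of Theorem \ref{thm:main}.

\subsection{The upper bound}

The expectation of \eqref{eq:energy} per site is
\begin{equation}\label{eq:Phi}
 \begin{aligned}
 \Phi_\lambda(t)&:=\ip{g_\lambda}{F^A_t+F^B_t-F_t}+g_\lambda(0)\rho_t\\
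 &\phantom{:}=\frac{\rho_t^2}\lambda+\ip{g_\lambda}{\alpha_t+\beta_t+\gamma_t}+g_\lambda(0)\rho_t.
 \end{aligned}
\end{equation}
By Proposition \ref{prop:pairs}, every term in the second line is nonnegative and nonincreasing in $\lambda$. For $0<\lambda\le1$, define
\[
 \cD_\lambda(t)=-\ip{L_Ag_\lambda}{\alpha_t}-\ip{L_Bg_\lambda}{\beta_t}.
\]
Lemma \ref{lem:form} and Proposition \ref{prop:pairs} show that $\cD_\lambda\ge0$ and that
\begin{equation}\label{eq:like-bound}
 \ip{g_\lambda}{\alpha_t+\beta_t}\le\frac C\lambda\cD_\lambda(t)+C\theta\lambda^{(d-1)/2}.
\end{equation}
We also have
\begin{equation}\label{eq:doubling}
 \Phi_{\lambda/2}(t)\le4\Phi_\lambda(t).
\end{equation}
To see this, apply \eqref{eq:sign} to $\alpha_t+\beta_t$ and to $\one_{\{0\}}$, and use $\ip{g_{\lambda/2}}{\gamma_t}\le2\rho_t^2/\lambda$.

Now take $f=g_\lambda$ in \eqref{eq:like} and \eqref{eq:unlike}. By \eqref{eq:resolvent} and \eqref{eq:exclusion}, $\ip{Lg_\lambda}{F_t}=\lambda\ip{g_\lambda}{F_t}$. The terms $g_\lambda(0)\nu_t$ cancel, and we obtain
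\[
 \Phi_\lambda'(t)=-\cD_\lambda(t)-\lambda\ip{g_\lambda}{F_t}
 -\ip{g_\lambda}{k^A_t}-\ip{\check g_\lambda}{k^B_t}.
\]
Discarding the last two terms leaves the basic inequality
\begin{equation}\label{eq:basic}
 \Phi_\lambda'(t)\le-\cD_\lambda(t)-\rho_t^2+\lambda\ip{g_\lambda}{\gamma_t}.
\end{equation}

\begin{proof}[Proof of the upper bound in \eqref{eq:main}]
Write $E(\lambda)=\theta\lambda^{(d-1)/2}+\lambda$. Apply Lemma \ref{lem:packing} to $\gamma_t$, with $h=\rho_t^2$ and $T=1/(2\lambda)$. By \eqref{eq:mass},
\[
 \lambda\ip{g_\lambda}{\gamma_t}\le\tfrac12\rho_t^2+C\lambda E(\lambda).
\]
Substituting in \eqref{eq:basic} gives
\[
 \Phi_\lambda'(t)\le-\cD_\lambda(t)-\tfrac12\rho_t^2+C\lambda E(\lambda).
\]
On the other hand, \eqref{eq:Phi}, \eqref{eq:like-bound} and $2\lambda\rho_t\le\rho_t^2+\lambda^2$ give
\[
 \lambda\Phi_\lambda(t)\le C\bigl(\rho_t^2+\cD_\lambda(t)+\lambda E(\lambda)\bigr).
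\]
Hence $\Phi_\lambda'\le-c\lambda\Phi_\lambda+C\lambda E(\lambda)$, and
\begin{equation}\label{eq:relax}
 \Phi_\lambda(t)\le e^{-c\lambda(t-s)}\Phi_\lambda(s)+CE(\lambda),\qquad 0\le s\le t.
\end{equation}

With $c$ as in \eqref{eq:relax}, choose $M\ge1$ such that $4e^{-cM}\le2^{-d-1}$. Put
\[
 \lambda_k=2^{-k},\qquad t_k=M2^k,\qquad x_k=\Phi_{\lambda_k}(t_k)/E(\lambda_k).
\]
By \eqref{eq:doubling} and \eqref{eq:relax},
\[
 \Phi_{\lambda_{k+1}}(t_{k+1})\le4\Phi_{\lambda_k}(t_{k+1})
 \le2^{-d-1}\Phi_{\lambda_k}(t_k)+CE(\lambda_k).
\]
Since $E(\lambda_k)\le2^dE(\lambda_{k+1})$, it follows that $x_{k+1}\le x_k/2+C$. Thus $x_k\le C$ for all large $k$. Only the threshold for $k$ depends on $\theta$.

For $t\in[t_k,t_{k+1}]$, another use of \eqref{eq:relax} gives $\Phi_{\lambda_k}(t)\le CE(\lambda_k)\le CE(1/t)$. Also $\lambda_k\le2M/t$. By monotonicity in $\lambda$, for all sufficiently large $t$,
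\begin{equation}\label{eq:potential-bound}
 \Phi_\lambda(t)\le CE(1/t)\qquad\text{whenever }\lambda\ge2M/t.
\end{equation}
Taking $\lambda=2M/t$ and using $\rho_t^2\le\lambda\Phi_\lambda(t)$, we conclude that
\[
 \rho_t^2\le C\bigl(\theta t^{-(d+1)/2}+t^{-2}\bigr).\qedhere
\]
\end{proof}

\subsection{The lower bound}

We obtain the two terms in \eqref{eq:main} separately. The second argument is a version of the fluctuation bounds in \cite{BL91,JJLS}, applied to a tube.

\begin{proof}[Proof of the lower bound in \eqref{eq:main}]
A removal requires a jump that brings an unlike pair together. Since $\gamma_t\ge0$,
\[
 -\rho_t'=\nu_t\le\sum_zr(z)F_t(-z)\le C\rho_t^2.
\]
As $\rho_0>0$, this gives $\rho_t\ge(\rho_0^{-1}+Ct)^{-1}$, which is at least $c/t$ for large $t$.

For the other term, let $t\ge1$, and write $[0,w]$ for the segment from $0$ to $w$. A tracer moves with mean velocity $v_A$ or $v_B$ at each moment. Hence $Z_t-Z_0$ is the sum of a point of $tv_A+[0,tv]$ and a martingale with second moment at most $Ct$. Choose a constant $K\ge\sqrt d$ such that this martingale has norm at most $K\sqrt t$ with probability at least $1/2$.

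Let $Q$ be the set of lattice points within distance $K\sqrt t$ of $[0,tv]$. Let $Q'$ be the set of lattice points within distance $2K\sqrt t$ of $tv_A+[0,2tv]$. Both sets have cardinality comparable to $t^{(d+1)/2}$. A tracer started in $Q$ lies in $Q'$ at time $t$ with probability at least $1/2$.

Work with $\omega_n$, where $[-n,n]^d\supset Q$. Let $N$ be the number of $A$-particles starting in $Q$, and put
\[
 X=\sum_{x\in Q'}\eta_t(x),\qquad\varphi(k)=\EE[X\mid N=k].
\]
Increasing $k$ by one amounts to adding an independent $A$-particle at a uniform point of $Q$. Therefore $\varphi(k+1)-\varphi(k)\ge1/2$. If $N'$ is an independent copy of $N$, then
\[
 2\,\EE|X|\ge\EE|\varphi(N)-\varphi(N')|\ge\tfrac12\EE|N-N'|\ge c\sqrt{\theta|Q|}
\]
whenever $\theta|Q|\ge1$. The last step follows from H\"older's inequality and the second and fourth moments of $N-N'$. As $n\to\infty$, the limit of $\EE|X|$ is at most $2\rho_t|Q'|$. This proves $\rho_t\ge c\sqrt\theta\,t^{-(d+1)/4}$ for large $t$.
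\end{proof}

\section{The mean-field constant}\label{sec:constant}

Let $d\ge4$. In this section, constants may also depend on $\theta$. We know that $\rho_t\asymp1/t$, so
\[
 I(t)=\int_t^\infty\rho_s^2\,ds
\]
is finite. We prove the rate equation in the integrated form
\begin{equation}\label{eq:rate}
 I(t)=G\rho_t+O(t^{-21/20}).
\end{equation}

\begin{proof}[Proof of \eqref{eq:constant}]
Fix a large $t$ and put $\lambda=t^{-9/10}$. We keep $\lambda$ fixed while the time variable $s$ ranges over $[t,\infty)$.

For the lower bound on $I(t)$, take $f=g_\lambda$ in \eqref{eq:unlike}. Using \eqref{eq:exclusion} and $F_s\le\rho_s^2$, we get
\[
 \frac d{ds}\ip{g_\lambda}{F_s}\le\lambda\ip{g_\lambda}{F_s}-g_\lambda(0)\nu_s
 \le\rho_s^2+g_\lambda(0)\rho_s'.
\]
Integration over $[t,\infty)$ gives $g_\lambda(0)\rho_t\le I(t)+\rho_t^2/\lambda$. By \eqref{eq:heat},
\[
 0\le G-g_\lambda(0)\le\lambda\int_0^\infty s\,\PP(W_s=0)\,ds\le C\lambda.
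\]
Hence $G\rho_t\le I(t)+Ct^{-11/10}$.

For the upper bound, apply Lemma \ref{lem:packing} with $T=t^{4/5}$. Since $d\ge4$ and $\gamma_s\le Ct^{-2}$,
\begin{equation}\label{eq:small-gamma}
 \ip{g_\lambda}{\gamma_s}\le Ct^{-6/5},\qquad s\ge t.
\end{equation}
Thus \eqref{eq:basic} becomes
\begin{equation}\label{eq:basic-high}
 \Phi_\lambda'(s)\le-\cD_\lambda(s)-\rho_s^2+Ct^{-21/10},\qquad s\ge t.
\end{equation}
By \eqref{eq:potential-bound}, $\Phi_\lambda(t)\le C/t$. As $\Phi_\lambda\ge0$, integrating \eqref{eq:basic-high} gives $\int_t^{2t}\cD_\lambda(s)\,ds\le C/t$. We can therefore choose $\tau\in[t,t+t^{19/20}]$ with $\cD_\lambda(\tau)\le Ct^{-39/20}$. At this time, \eqref{eq:like-bound} yields
\[
 \ip{g_\lambda}{\alpha_\tau+\beta_\tau}\le Ct^{-21/20}.
\]
Together with \eqref{eq:Phi}, \eqref{eq:small-gamma} and $\rho_\tau\le\rho_t$, this shows that
\[
 \Phi_\lambda(\tau)\le G\rho_t+Ct^{-21/20}.
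\]
Now integrate \eqref{eq:basic-high} from $\tau$ to $t^{21/20}$ to obtain
\[
 \int_\tau^{t^{21/20}}\rho_s^2\,ds\le G\rho_t+Ct^{-21/20}.
\]
The intervals $[t,\tau]$ and $[t^{21/20},\infty)$ each contribute at most $Ct^{-21/20}$ to $I(t)$, because $\rho_s\le C/s$. This proves \eqref{eq:rate}.

Since $\rho_t\ge c/t$, it follows that
\[
 \left(\frac1I\right)'(t)=\frac{\rho_t^2}{I(t)^2}=\frac1{G^2}+O(t^{-1/20}).
\]
Hence $tI(t)=G^2+O(t^{-1/20})$. A final use of \eqref{eq:rate} gives \eqref{eq:constant} and completes the proof of Theorem \ref{thm:main}.
\end{proof}

\section{Extensions}\label{sec:extensions}

We record two consequences of the arguments above. The first drops the assumption on the supports, so one type may be immobile.

\begin{proposition}\label{prop:degenerate}
Let $r_A,r_B$ be any finitely supported rates with $v\ne0$. For every $\theta>0$ and all sufficiently large $t$, we have $\rho_t\le C\sqrt{\theta/t}$. If $d=1$, then also $\rho_t\ge c\sqrt{\theta/t}$.
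\end{proposition}

\begin{proof}
The assumption on the supports was used only for \eqref{eq:nash} and Lemma \ref{lem:packing}. In particular, \eqref{eq:doubling}, \eqref{eq:basic}, the inequality $\cD_\lambda\ge0$ and the lower bound in \eqref{eq:main} remain valid. From $g_\lambda\le G$ and \eqref{eq:mass} we get
\[
 \ip{g_\lambda}{\alpha_t+\beta_t+\gamma_t}\le2G\theta.
\]
Consequently,
\[
 \Phi_\lambda'\le-\rho_t^2+2G\theta\lambda,\qquad
 \lambda\Phi_\lambda\le\rho_t^2+2G\theta\lambda+G\lambda\rho_t.
\]
These give \eqref{eq:relax} with $E(\lambda)=\theta+\lambda$. The iteration that follows \eqref{eq:relax} then yields $\rho_t^2\le C(\theta/t+t^{-2})$ for large $t$.
\end{proof}

The second shows that a small imbalance leaves the power law intact for a long time.

\begin{proposition}\label{prop:imbalance}
Assume the hypotheses of Theorem \ref{thm:main}, and start the $A$-particles with density $\theta$ and the $B$-particles with density $\theta+\delta$, where $\delta>0$. Then the density $\widetilde\rho_t$ of $A$-particles satisfies
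\[
 \widetilde\rho_t\asymp t^{-\min\{(d+1)/4,\,1\}}
 \qquad\text{for }1\le t\le c\,\delta^{-\max\{4/(d+1),\,1\}},
\]
with constants that depend on $\theta$ but not on $\delta$.
\end{proposition}

\begin{proof}
Construct the new system $\widetilde\eta$ from the balanced system $\eta$ by adding independent $B$-particles with density $\delta$. Lemma \ref{lem:tracer} gives $\widetilde\eta_t\le\eta_t$. Removals preserve the difference of the two densities, so $\EE[\eta_t(0)-\widetilde\eta_t(0)]=\delta$. Taking positive parts, we obtain $\rho_t-\delta\le\widetilde\rho_t\le\rho_t$. For $c$ small enough, Theorem \ref{thm:main} gives $\rho_t\ge2\delta$ throughout the stated range, and the claim follows.
\end{proof}

\end{document}
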